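\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{assum}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Strong invariance and mixing of Gibbs measures for non-integrable KdV-type equations on the real line}
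\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Hamiltonian equations $\partial_tu+\partial_x^3u=\partial_x\nabla V(u)$ on the real line, where $u$ takes values in $\R^n$ and $V$ is a confining potential of at most quartic growth. We prove that the infinite volume Gibbs measure is invariant under a deterministic flow, that this flow is unique among spatially homogeneous solutions, and that it is the limit of the periodic flows. A flow was known only for the modified KdV equation, through complete integrability. If moreover the eigenvalues of $\nabla^2V$ stay in an interval $[a,b]$ with $0<a$ and $b/a<7+4\sqrt3$, we prove that time correlations decay exponentially and that the flow has the Kolmogorov property. The proofs use Yudovich's argument on the probability space, a normal form in $H^{-1/2}$, and exponential weights.
\end{abstract}

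\tableofcontents

\section{Introduction and setting}

\subsection{Introduction}

We construct the Gibbs dynamics of KdV-type equations on $\R$ without complete integrability, and we show that it is exponentially mixing for an explicit family of nonlinearities.

The equations under study are
\begin{equation}\label{eq}
\partial_tu+\partial_x^3u=\partial_xF(u),\qquad F=\nabla V,\qquad u:\R\times\R\to\R^n .
\end{equation}
They have the form $\partial_tu=J\nabla H(u)$, with $J=\partial_x$ and
$$
H(u)=\int\frac12|\partial_xu|^2+V(u).
$$
The Gibbs measure $\rho$, formally $e^{-H(u)}du$, is the law of a stationary diffusion in the variable $x$. Its samples are unbounded and have the regularity of Brownian motion. Statistical mechanics asks two questions about it. Does \eqref{eq} define a flow that preserves $\rho$? If so, does this flow return to equilibrium?

On the circle, the first question goes back to Lebowitz, Rose and Speer \cite{LRS}. Bourgain \cite{B94} answered it for the nonlinear Schr\"odinger equation (NLS), KdV and mKdV. Higher powers in the KdV family were treated by Richards \cite{Ri} and by Chapouto and Kishimoto \cite{CK}, and weak solutions were built in \cite{ORT}. On the line, flows are available for wave equations \cite{MV}, for the cubic NLS \cite{B00}, and for NLS up to the quintic power \cite{BS}.

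For a large class of operators $J$ and of potentials, Cacciafesta and de Suzzoni \cite{CdS} obtained a weak form of invariance on the line by the compactness method of \cite{BTT}. They construct a random solution whose law at each time is $\rho$. They point out that this solution need not be a function of its initial datum, and they leave aside \emph{strong invariance}, that is, invariance under an almost surely defined flow. When $J=\partial_x$ the nonlinearity loses a derivative, and to our knowledge strong invariance on the line has been proved in one case only. This is the real defocusing mKdV equation, treated by Forlano, Killip and Vi\c san \cite{FKV}. Their proof, like that of the invariance of white noise for KdV \cite{KMV}, relies on commuting flows and hence on integrability. The answers to the second question that we know of for nonlinear Hamiltonian PDEs on the line also concern integrable models, namely sinh-Gordon \cite{McK} and, very recently, KdV with white noise \cite{WN}.

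Our first result is strong invariance for every potential of at most quartic growth. A random solution is called \emph{homogeneous} if its law is invariant under the translations $\tau_y$ in $x$. The word \emph{admissible} refers to three moment bounds (Definition \ref{def-adm}), which hold in particular if the law of $u(t)$ is $\rho$ for every $t$.

\begin{theo}\label{th1}
Under Assumption \ref{as1}, there is a Borel map $\Psi:\cC(\R;\R^n)\to\cC(\R^2;\R^n)$ with the following properties, where $\Phi_t\phi=\Psi(\phi)(t,\cdot)$.
\begin{enumerate}
\item[(i)] For $\rho$-almost every $\phi$, the function $\Psi(\phi)$ is a global solution of \eqref{eq} in the sense of distributions, with initial datum $\phi$.
\item[(ii)] Each $\Phi_t$ preserves $\rho$. For all $s,t,y\in\R$, we have $\Phi_{t+s}=\Phi_t\circ\Phi_s$ and $\Phi_t\circ\tau_y=\tau_y\circ\Phi_t$ almost everywhere.
\item[(iii)] If $u$ is an admissible homogeneous solution and $u(0)$ has law $\rho$, then $u=\Psi(u(0))$ almost surely.
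\item[(iv)] For $L\ge3$, statements (i)--(iii) hold for the $L$-periodic Gibbs measure $\rho_L$, with a map $\Psi_L$. Let $\phi_L$ and $\phi$ have laws $\rho_L$ and $\rho$. If $\phi_L\to\phi$ in probability in $\cC(\R)$ as $L\to\infty$, then $\Psi_L(\phi_L)\to\Psi(\phi)$ in probability in $\cC(\R^2)$.
\end{enumerate}
\end{theo}

\begin{remark}
No convexity or symmetry of $V$ is required. The theorem applies to every polynomial of degree four on $\R^n$ whose quartic part is positive definite. For $n=1$ this gives a new construction of the mKdV Gibbs flow of \cite{FKV}. For $n=2$ it covers the complex equation
$$
\partial_tu+\partial_x^3u=\partial_x(|u|^2u).
$$
This is the defocusing form of the equation of Karney, Sen and Chu \cite{KSC}, which is regarded as non-integrable, unlike the equation with nonlinearity $|u|^2\partial_xu$. Non-polynomial examples such as $F(u)=u^3+\sin u$ are covered too.

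All temperatures are included, by rescaling $u$ and $V$. Adding $cu$ to $F$ only composes the flow with $\tau_{ct}$. Hence the theorem also applies to the measures $e^{-H-\frac12\int|u|^2}du$ used in \cite{CdS}.
\end{remark}

Our second result answers the second question for potentials whose Hessian is pinched.

\begin{theo}\label{th2}
Under Assumption \ref{as2}, let $0<\gamma<(\frac{\sqrt3}2-\kappa)m^{3/2}/\sqrt8$. Let $\varphi_1,\dots,\varphi_d\in\cC_c^\infty(\R;\R^n)$, and set $X(t)=(\int\Phi_t\phi\cdot\varphi_i\,dx)_{i\le d}$. There is a constant $C$ such that, for all $\ell\ge1$, all $t_1,\dots,t_\ell\ge0$, and all $f\in\cC^1_b((\R^d)^\ell)$, $g\in\cC^1_b(\R^d)$,
\begin{equation}\label{mix}
\Big|\Cov_\rho\Big(f\big(X(t_1),\dots,X(t_\ell)\big),\,g(X(0))\Big)\Big|\le C\|\nabla g\|_{L^\infty}\sum_{j=1}^\ell\|\nabla_jf\|_{L^\infty}\,e^{-\gamma t_j}.
\end{equation}
Moreover, $\Phi_t$ is a Kolmogorov automorphism of $(\cC(\R),\rho)$ for every $t\ne0$.
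\end{theo}

\begin{remark}
In particular, $\rho$ is ergodic and mixing of all orders, and every initial law that is absolutely continuous with respect to $\rho$ converges weakly to $\rho$ as $t\to\pm\infty$. The nonlinearity need not be small. Examples are $F(u)=u+a\sin u$ with $|a|<\sqrt3/2$, and $F(u)=u+u^3/(1+u^2)$, at any temperature. There is no noise and no damping, and the same Hamiltonian defines the measure and the flow. The mechanism is convective: all linear waves travel to the left, and they sweep disturbances out of any bounded window.
\end{remark}

\begin{remark}
Three things are not proved here. Nonlinearities that grow faster than cubically, such as $u^5$, remain open on the line. Theorem \ref{th2} does not cover unbounded Hessians. Finally, (iii) says nothing about solutions that are not homogeneous.
\end{remark}

The existence of weak solutions follows the method of \cite{BTT,CdS}. The main new step is uniqueness, and the passage from uniqueness to a flow is in the spirit of Yamada--Watanabe and of Gy\"ongy--Krylov \cite{GK}. Let $w$ be the difference of two jointly homogeneous solutions. It solves $\partial_tw+\partial_x^3w=\partial_x(Gw)$, where the symmetric matrix $G$ is only H\"older continuous.

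As in the theory of homogeneous statistical solutions \cite{VF}, we replace the integral in $x$ by the expectation. No spatial cut-off is then needed, and the infinite speed of propagation plays no role. We measure $w$ in $H^{-1/2}$. In this norm the transport part of $\partial_x(Gw)$ cancels exactly, and only an interaction between frequencies of the same sign survives. We remove its non-resonant part by one normal form correction, a device used for KdV and mKdV in \cite{BIT,KO,MPV}.

We do not look for cancellations in the resonant remainder. We bound it pointwise by a square function of the type $\sum_{N\le2^q}N|u_N(x)|^2$, where $u_N$ is the part of $u$ at frequency $N$. Under $\rho$, this behaves like a $\chi^2$ variable with $q$ degrees of freedom, so its $q$-th moment norm is $O(q)$. That is exactly the growth allowed by Yudovich's argument \cite{Yu}, which we run on the probability space.

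The restriction on $V$ has a simple heuristic origin. If $F$ grows like $|u|^r$, a peak of height $h$ has probability about $\exp(-h^{(r+3)/2})$ and may amplify perturbations at the rate $h^{3(r-1)/2}$. The first exponent dominates when $r\le3$. The same balance gives the quintic threshold for NLS in \cite{BS}.

For Theorem \ref{th2}, we show that the gradient of a local observable at time $t$ is exponentially small in an exponentially weighted norm. Such weights were introduced for KdV by Kato \cite{Ka} and used for solitary waves by Pego and Weinstein \cite{PW}. A covariance inequality of Helffer--Sj\"ostrand type \cite{HS} turns this into decay of correlations.

The rest of this section fixes the assumptions and notations. In Section 2, we reduce Theorem \ref{th1} to moment bounds and a stability estimate. We prove these in Section 3. Section 4 contains the proof of Theorem \ref{th2}.

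\subsection{Assumptions and notations}

We write $\an x=\sqrt{1+|x|^2}$, $D=\sqrt{1-\partial_x^2}$, $\T_L=\R/L\Z$, and $\delta_yf(x)=f(x+y)-f(x)$. Spaces of continuous functions carry the topology of locally uniform convergence. The dot product and the tensors $\nabla^kV$ are extended to complex vectors by multilinearity, without conjugation.

\paragraph{Assumptions on the equation.}

\begin{assum}\label{as1}
$V\in\cC^4(\R^n;\R)$, and there are $r\in[1,3]$ and $c_V,C_V>0$ such that
$$
V(z)\ge c_V|z|^{r+1}-C_V,\qquad|\nabla^kV(z)|\le C_V\an z^{\max(r+1-k,\,0)}\quad(k=2,3,4).
$$
\end{assum}

\begin{assum}\label{as2}
Assumption \ref{as1} holds with $r=1$, and there are $m>0$ and $0\le\kappa<\sqrt3/2$ such that $\|\nabla^2V(z)-mI\|\le\kappa m$ for all $z$, in operator norm.
\end{assum}

We set $W(z)=V(z)-\frac m2|z|^2$. In Sections 1--3 we take $m=c_V$, so that $W$ is bounded from below. In Section 4, $m$ is the constant of Assumption \ref{as2}.

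\paragraph{Notations on measures.}
Let $\mu_L$ be the centered Gaussian measure with covariance $(m-\partial_x^2)^{-1}$ on $\T_L$. The periodic Gibbs measure is $d\rho_L=Z_L^{-1}\exp(-\int_{\T_L}W(u))\,d\mu_L$, which we view as a measure on $\cC(\R)$.

The operator $T_V=-\frac12\Delta+V$ on $L^2(\R^n)$ has a simple lowest eigenvalue $E_V$, with a positive normalized eigenfunction $\Omega_V$. Its semigroup is trace class. Let $\mathbb W_z$ be the Wiener measure started at $z$. By the Feynman--Kac formula \cite{Si}, for $\ell<L$ the law of $u|_{[0,\ell]}$ under $\rho_L$ is
\begin{equation}\label{FK}
p_{L,\ell}\big(u(0),u(\ell)\big)\,e^{-\int_0^\ell V(u)}\,dz\,\mathbb W_z(du),\qquad p_{L,\ell}(z,z')=\frac{e^{-(L-\ell)T_V}(z,z')}{\operatorname{tr}e^{-LT_V}}.
\end{equation}
The Gibbs measure on the line, $\rho=\rho_\infty$, is given by \eqref{FK} with $p_{\infty,\ell}=e^{\ell E_V}\Omega_V\otimes\Omega_V$. These measures do not depend on $m$, and they are invariant under translations and reflections in $x$.

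\paragraph{Homogeneous fields and norms.}
For a homogeneous random field $f$, we set $\|f\|_k=(\E|f(0)|^k)^{1/k}$. The fields that we compare are always jointly homogeneous and have all moments. We use the following elementary facts freely.
\begin{itemize}
\item Convolution with an $L^1$ kernel is bounded for each norm $\|\cdot\|_k$. Its transpose for the pairing $\E[f\cdot g]$ is convolution with the reflected kernel. The expectation of an $x$-derivative vanishes.
\item Samples are tempered distributions, so the usual rules on Fourier supports of products apply.
\item There is a finite measure $\sigma_f$ such that a multiplier with symbol $a$ satisfies $\|a(-i\partial_x)f\|_2^2=\int|a|^2d\sigma_f$. If $\|\delta_yf\|_2\le C|y|^{1/2}$, then averaging over $|y|\le2/K$ gives $\sigma_f(\{|\xi|\ge K\})\lesssim C^2/K$.
\end{itemize}

\begin{definition}\label{def-adm}
A homogeneous field $f$ on $\R$ is \emph{$A$-admissible} if, for all $k\ge2$, $y\in\R$ and $R\ge2$,
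\begin{gather}
\|f\|_k\le Ak^{2/(r+3)},\qquad\|\delta_yf\|_k\le A\sqrt{k|y|},\label{A12}\\
\Big\|\Big(\int_\R\frac{|\delta_yf|^2}{y^2+R^{-2}}\,dy\Big)^{1/2}\Big\|_k\le A\sqrt{k+\log R}.\label{A3}
\end{gather}
A \emph{homogeneous solution} is a random element $u$ of $\cC(\R^2;\R^n)$ that almost surely solves \eqref{eq} in the sense of distributions, and whose law is invariant under translations in $x$. It is \emph{admissible} if for each $T$ there is an $A$ such that $u(t)$ is $A$-admissible for $|t|\le T$.
\end{definition}

\paragraph{Invariance in finite dimension.}
Let $\Pi_K$ be the projection of $L^2(\T_L;\R^n)$ onto the frequencies $|\xi|\le K$. For $\varepsilon\ge0$, let $P_\varepsilon=e^{\varepsilon\partial_x^2}$ and $P=\Pi_KP_\varepsilon$. On the range of $\Pi_K$, consider
$$
H_{\varepsilon,L,K}(u)=\int_{\T_L}\frac12|\partial_xu|^2+\frac m2|u|^2+W(Pu)
$$
and its Hamiltonian equation
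\begin{equation}\label{gal}
\partial_tu+\partial_x^3u=\partial_x\big(mu+P\nabla W(Pu)\big).
\end{equation}
This ODE is divergence free and conserves the coercive function $H_{\varepsilon,L,K}$. Its flow is therefore global and preserves the probability measure $\nu_{\varepsilon,L,K}\propto e^{-H_{\varepsilon,L,K}}du$. We call the solution whose datum has this law the \emph{Galerkin process}. Its law is invariant under translations in $t$ and in $x$. The measure $\nu_{0,L,K}$ does not depend on $m$.

\section{Compactness and the reduction to moment and stability estimates}

\subsection{Compactness}

\begin{lemma}\label{lem-comp}
Let $(u_j)$ be either a sequence of homogeneous solutions, or a sequence of Galerkin processes with $\varepsilon_j\to0$ and $K_j\to\infty$. Assume that for each $k$, uniformly in $j$, $t$ and $y$,
\begin{equation}\label{rough}
\|u_j(t)\|_k\le C_k,\qquad\|\delta_yu_j(t)\|_k\le C_k|y|^{1/2}.
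\end{equation}
Then the laws of the $u_j$ are tight in $\cC(\R^2)$, and every limit point is the law of a homogeneous solution.
\end{lemma}

\begin{proof}
Write the equation as $\partial_tu_j+\partial_x^3u_j=\partial_xf_j$. For a periodic homogeneous field, $\|f\|_k^k=L^{-1}\E\int_{\T_L}|f|^k$. So, by M.~Riesz's theorem, $P$ is bounded for $\|\cdot\|_k$ uniformly in its parameters when $1<k<\infty$. Hence $f_j(t)$ is bounded in all these norms.

In the Galerkin case, the bound on spectral measures shows that $(1-P)u_j$ and $(1-P)\nabla W(u_j)$ tend to zero in $\|\cdot\|_2$, and then in every $\|\cdot\|_k$ by interpolation. Thus $\sup_t\|f_j(t)-F(u_j(t))\|_2\to0$ in both cases.

Mollifying in $x$ at a scale $h\le1$ and using the equation, we get
$$
\|u_j(t)-u_j(s)\|_k\le C_k\big(h^{1/2}+h^{-3}|t-s|\big).
$$
The choice $h=|t-s|^{2/7}$ gives the bound $C_k|t-s|^{1/7}$ for $|t-s|\le1$. Tightness follows from Kolmogorov's criterion.

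For a test function $\varphi$, the functional
$$
u\mapsto\iint u\cdot(\partial_t+\partial_x^3)\varphi-F(u)\cdot\partial_x\varphi
$$
is continuous on $\cC(\R^2)$, and it tends to zero in probability along $u_j$. It therefore vanishes almost surely under any limit law. We conclude by using a countable dense family of test functions.
\end{proof}

\subsection{Reduction to moment and stability estimates}

The next two propositions are proved in Section 3.

\begin{proposition}\label{prop-mom}
There is a constant $A$ such that a field with law $\rho_L$ is $A$-admissible for every $L\in[3,\infty]$. Moreover, $\rho_L\to\rho$ weakly as $L\to\infty$.
\end{proposition}

\begin{proposition}\label{prop-stab}
For each $A$ there are $\tau,C>0$, depending only on $A$ and $V$, with the following property. Let $(u,v)$ be a jointly homogeneous pair of solutions such that $u(t)$ and $v(t)$ are $A$-admissible for all $t$ in an interval $I$. Then $d(t)=\|D^{-1/2}(u-v)(t)\|_2^2$ satisfies
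$$
d(t)\le C\,d(s)^{1/2}\qquad\text{for all }s,t\in I\text{ with }|t-s|\le\tau .
$$
In particular, if $u=v$ almost surely at one time of $I$, then $u=v$ almost surely on $I$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th1}]
\emph{Existence.} Fix $L\in[3,\infty)$. The density of $\nu_{0,L,K}$ with respect to the Gaussian measure $(\Pi_K)_*\mu_L$ is bounded uniformly in $K$. Indeed, $W$ is bounded from below, and the normalizing constant is bounded from below by Jensen's inequality. So \eqref{rough} holds uniformly in $K$. Since $\Pi_K\phi\to\phi$ in $\cC(\T_L)$ in $\mu_L$-probability, dominated convergence gives
\begin{equation}\label{galconv}
\nu_{0,L,K}\to\rho_L\quad\text{weakly as }K\to\infty .
\end{equation}
Lemma \ref{lem-comp} yields a homogeneous solution whose law $\PP_L$ is invariant under time translations and has marginal $\rho_L$ at each time. By Proposition \ref{prop-mom}, the lemma applies again as $L\to\infty$. It yields a law $\PP_\infty$ with the same properties and with marginal $\rho$. All these solutions are admissible.

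\emph{Uniqueness.} Let $L\in[3,\infty]$. Let $\PP$ and $\mathbb Q$ be the laws of two admissible homogeneous solutions with initial law $\rho_L$. Disintegrate them over the initial datum into kernels $\PP^\phi$ and $\mathbb Q^\phi$. By uniqueness of disintegrations, for each $y$ we have $\PP^{\tau_y\phi}=(\tau_y)_*\PP^\phi$ for almost every $\phi$, and likewise for $\mathbb Q$. Hence
$$
\int\PP^\phi\otimes\mathbb Q^\phi\,d\rho_L(\phi)
$$
is the law of a jointly homogeneous pair $(u,v)$ with $u(0)=v(0)$. Proposition \ref{prop-stab} gives $u=v$ almost surely. A product of probability measures is carried by the diagonal only if both factors are the same Dirac mass. Taking $\PP=\PP_L$, we obtain a Borel map $\Psi_L$ such that $\PP_L^\phi=\mathbb Q^\phi=\delta_{\Psi_L(\phi)}$ almost everywhere, for every such $\mathbb Q$. With $\Psi=\Psi_\infty$, this proves (i), (iii) and the invariance of the measure.

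If $u$ has law $\PP_L$, so do $u(s+\cdot)$ and $\tau_yu$. Hence $u(s+\cdot)=\Psi_L(u(s))$ and $\tau_yu=\Psi_L(\tau_yu(0))$ almost surely. This completes (ii).

\emph{Convergence.} By Lemma \ref{lem-comp} and (iii), $\PP_L\to\PP_\infty$. So the pairs $(\Psi_L(\phi_L),\Psi(\phi))$ are tight as $L\to\infty$. In any limit $(u,v)$, both components have law $\PP_\infty$, and $u(0)=v(0)$. Therefore $u=\Psi(u(0))=v$. Every limit is thus carried by the diagonal, which proves (iv).
\end{proof}

\section{Proofs of the estimates}

\subsection{Estimates on the measures}

\begin{proof}[Proof of Proposition \ref{prop-mom}]
The kernel of $e^{-T_V}$ is bounded by a constant times the free heat kernel. So the functions $e^{-T_V}(z,\cdot)$ are bounded in $L^2$, uniformly in $z$. Write $e^{-sT_V}=e^{-T_V}e^{-(s-2)T_V}e^{-T_V}$ for $s\ge2$. By the spectral theorem, $e^{sE_V}e^{-sT_V}(z,z')$ is uniformly bounded and converges to $\Omega_V(z)\Omega_V(z')$ as $s\to\infty$. Also, $e^{LE_V}\operatorname{tr}e^{-LT_V}$ decreases to $1$. Hence $p_{L,\ell}\to p_{\infty,\ell}$ pointwise, and $\rho_L\to\rho$ by Scheff\'e's lemma. We also obtain $p_{L,1}\le C$ for $L\in[3,\infty]$.

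Let $u$ have law $\rho_L$, and let $Y=\int_0^1|u|^{r+1}$. Let $\mathcal F\ge0$ be a functional of the increments $(u(y)-u(0))_{0\le y\le1}$, and let $\beta$ be a Brownian motion started at $0$. By \eqref{FK},
\begin{equation}\label{dom}
\E\big[e^{c_VY/2}\mathcal F\big]\le C\,\E\Big[\mathcal F(\beta)\int_{\R^n}e^{-\frac{c_V}2\int_0^1|z+\beta(y)|^{r+1}dy}\,dz\Big]\le C\,\E[\mathcal F(\beta)].
\end{equation}
The last step uses Jensen's inequality in $y$, followed by integration in $z$. It follows that $\|Y\|_k\lesssim k$, and that $\|\sup_{0\le y\le h}|u(y)-u(0)|\|_k\lesssim\sqrt{kh}$ for $h\le1$. Now
$$
|u(0)|\le(Y/h)^{1/(r+1)}+\sup_{0\le y\le h}|u(y)-u(0)|.
$$
The choice $h=k^{-(r-1)/(r+3)}$ gives $\|u\|_k\lesssim k^{2/(r+3)}\le\sqrt k$. This proves \eqref{A12}, where the increments with $|y|\ge1$ are bounded by $2\|u\|_k$.

In \eqref{A3}, the region $|y|\ge1$ contributes $O(\sqrt k)$, by Minkowski's inequality. By reflection symmetry and \eqref{dom}, it remains to estimate
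$$
\mathcal N(\beta)=\Big(\int_0^1\frac{|\beta(y)|^2}{y^2+R^{-2}}\,dy\Big)^{1/2}.
$$
We have $\E\mathcal N(\beta)^2\lesssim\log R$. By Hardy's inequality, $\mathcal N(h)\le2\|h'\|_{L^2}$ whenever $h(0)=0$. So the seminorm $\mathcal N$ is $2$-Lipschitz along the Cameron--Martin space. Gaussian concentration gives $\|\mathcal N(\beta)\|_k\lesssim\sqrt{\log R}+\sqrt k$.
\end{proof}

\subsection{Stability}

We now prove Proposition \ref{prop-stab}. Set $w=u-v$, and for $\theta\in[0,1]$ set
$$
u^\theta=\theta u+(1-\theta)v,\qquad F^\theta=\theta F(u)+(1-\theta)F(v),\qquad G=\int_0^1\nabla^2V(u^\theta)\,d\theta .
$$
The matrix $G$ is real and symmetric, and
\begin{equation}\label{diff}
\partial_tw+\partial_x^3w=\partial_x(Gw),\qquad\partial_tu^\theta+\partial_x^3u^\theta=\partial_xF^\theta .
\end{equation}
By the moment bounds, these equations may be convolved in $x$ with any Schwartz function. The convolved fields are then indefinite time integrals of fields that are bounded in every norm $\|\cdot\|_k$. This justifies differentiating expectations of their products, for almost every $t$.

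\paragraph{Parameters.}
Let $C_0\ge4$ be a constant to be chosen, and let $q\ge C_0$ be an integer. Implicit constants depend only on $A$ and $V$. In particular, they do not depend on $q$, $C_0$, $t$ or $\theta$. Set
$$
\Lambda=q^{1/3},\qquad N_0=C_0\Lambda,\qquad N_1=2^qN_0,\qquad\eta=2^{-q},\qquad\frac1p=\frac12-\frac1{2q}.
$$
Note that $\log N_1\lesssim q$. In sums, $M$ and $N$ range over $\{2^jN_0:j\ge1\}$.

\paragraph{Frequency decomposition.}
Let $\chi:\R\to[0,1]$ be smooth and even, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. We use three families of multipliers.
\begin{itemize}
\item $S_N$ has symbol $\chi(\xi/N)$.
\item $\Delta_N$ has symbol $1_{\xi>0}\big(\chi(\xi/N)-\chi(2\xi/N)\big)$, which is supported in $[N/2,2N]$.
\item $R_N$ has symbol $\tilde\chi(\xi/N)$, where $\tilde\chi\in\cC^\infty_c((-\infty,0))$ equals $1$ on $[-5,-1/8]$.
\end{itemize}
Put $w_0=S_{N_0}w$, $w_N=\Delta_Nw$ and $w^+=\sum_Nw_N$. Then $w=w_0+2\Re w^+$. The series converges in every norm $\|\cdot\|_k$, by \eqref{A12}.

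\paragraph{Energy.}
Define
$$
E(t)=\int\alpha(\xi)\,d\sigma_{w(t)}(\xi),\qquad\alpha(\xi)=\frac{\chi(\xi/N_0)}{N_0}+\frac{1-\chi(\xi/N_0)}{|\xi|}\sim\frac1{N_0+|\xi|}.
$$
Then $N_0^{-1}d\lesssim E\lesssim d$. H\"older's inequality will produce the slightly larger quantity
$$
\cD=\eta+N_0^{-1}\|w_0\|_p^2+\sum_NN^{-1}\|w_N\|_p^2 .
$$
Finally, let $a_M^\theta=\nabla^3V(S_Mu^\theta)$, and define the fields $\omega_N\ge0$ and $\Theta\ge0$ by
$$
\omega_N^2=\int_\R\frac N{\an{Ny}^4}\big(|\delta_yu|^2+|\delta_yv|^2\big)\,dy,\qquad\Theta^2=\sum_{N\le N_1}N\omega_N^2 .
$$
If $\mathcal K$ is a Schwartz function with mean zero, the convolution of $u^\theta$ with $N\mathcal K(N\cdot)$ is pointwise $O(\omega_N)$. Likewise, $|u^\theta-S_Nu^\theta|\lesssim\omega_N$.

The proof is split into four lemmas. The first collects bounds on the coefficients.

\begin{lemma}\label{lem-coef}
For $2\le k\le8q$,
\begin{equation}\label{coef}
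\|G\|_k\lesssim\Lambda^2,\qquad\|a_M^\theta\|_k\lesssim\Lambda,\qquad\|\omega_N\|_k\lesssim\Lambda^{3/2}N^{-1/2},\qquad\|\Theta\|_k\lesssim\Lambda^{3/2}.
\end{equation}
Pointwise,
\begin{equation}\label{para}
R_NG=\int_0^1a_M^\theta\,R_Nu^\theta\,d\theta+O(\omega_N^2+\omega_M\omega_N).
\end{equation}
Moreover,
\begin{equation}\label{sqG}
\Big\|\Big(\sum_{N\le N_1}N|R_NG|^2\Big)^{1/2}\Big\|_{2q}\lesssim\Lambda^{5/2},\qquad\|R_NG\|_4+\|w_N\|_4\lesssim N^{-1/2}.
\end{equation}
\end{lemma}

The second contains Yudovich's interpolation and a product estimate.

\begin{lemma}\label{lem-prod}
We have $\cD\lesssim E+\eta$. For $z\in\{w,w^+\}$ and $M=2^jN_0$ with $j\ge0$,
\begin{equation}\label{prod}
\|S_{2M}(Gz)\|_2\lesssim\Lambda^2M^{1/2}\cD^{1/2}.
\end{equation}
\end{lemma}

The third isolates the terms that cannot be estimated directly, and the fourth removes them. For $M\le N\le N_1$, put
$$
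I_{MN}^\theta=\E\,a_M^\theta\big[w_M,w_N,R_Nu^\theta\big],\qquad B_{MN}^\theta=\E\,a_M^\theta\big[\partial_x^{-1}w_M,\partial_x^{-1}w_N,\partial_x^{-1}R_Nu^\theta\big].
$$
Let $c_{MN}=2$ if $M<N$, and $c_{NN}=1$.

\begin{lemma}\label{lem-en}
The function $E$ is Lipschitz, and
$$
\frac{dE}{dt}=4\Im\sum_{M\le N\le N_1}c_{MN}\int_0^1I^\theta_{MN}\,d\theta+O(C_0q\cD).
$$
\end{lemma}

\begin{lemma}\label{lem-nf}
We have
$$
\sum_{M\le N\le N_1}|B_{MN}^\theta|\lesssim C_0^{-5/2}\cD,\qquad\sum_{M\le N\le N_1}\Big|\frac d{dt}B_{MN}^\theta+3I_{MN}^\theta\Big|\lesssim q\cD .
$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-coef}]
Since $r\le3$, we have $\frac{2(r-1)}{r+3}\le\frac23$ and $\frac{2(r-2)}{r+3}\le\frac13$. Together with Assumption \ref{as1} and \eqref{A12}, this gives the first two bounds in \eqref{coef}. It also gives $\|b\|_k\lesssim\Lambda$ for $b=\int_0^1|\nabla^3V(u^\theta)|\,d\theta$. By Minkowski's inequality and \eqref{A12}, $\|\omega_N\|_k\lesssim\sqrt{k/N}$. Next,
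$$
\sum_{N\le N_1}\frac{N^2}{\an{Ny}^4}\lesssim\frac1{y^2+N_1^{-2}},
$$
so \eqref{A3} gives $\|\Theta\|_k\lesssim\sqrt{k+\log N_1}\lesssim\sqrt q=\Lambda^{3/2}$.

Since $\nabla^4V$ is bounded, Taylor's formula gives
$$
\delta_yG=\int_0^1\nabla^3V(u^\theta)\,\delta_yu^\theta\,d\theta+O\big(|\delta_yu|^2+|\delta_yv|^2\big).
$$
The kernel of $R_N$ has mean zero. Integrating against it, we get
$$
R_NG=\int_0^1\nabla^3V(u^\theta)\,R_Nu^\theta\,d\theta+O(\omega_N^2).
$$
This implies \eqref{para}, because $|\nabla^3V(u^\theta)-a^\theta_M|\lesssim\omega_M$. It also implies $|R_NG|\lesssim b\,\omega_N+\omega_N^2$, and hence
$$
\sum_{N\le N_1}N|R_NG|^2\lesssim b^2\Theta^2+N_0^{-1}\Theta^4 .
$$
The first bound in \eqref{sqG} now follows from \eqref{coef} and $N_0\ge\Lambda$. For the second, use $|w_N|\lesssim\omega_N$, $\|b\|_8\lesssim1$ and $\|\omega_N\|_8\lesssim N^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-prod}]
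We have $\frac1p=\frac{1-\vartheta}2+\frac\vartheta4$ with $\vartheta=2/q$. If $p$ is replaced by $2$ in the expression for $\cD-\eta$, the result is $O(E)$. If it is replaced by $4$, the result is $O(1)$. By H\"older's inequality, in probability and in the sum,
$$
\cD-\eta\lesssim E^{1-2/q}\le(E+\eta)\,\eta^{-2/q}=4(E+\eta).
$$

To prove \eqref{prod}, expand $z$ into the pieces $w_0$, $w_N$ and $\overline{w_N}$. Since $G$ is real, the last two are treated alike. For $N<16M$,
$$
\|Gw_N\|_2\le\|G\|_{2q}\|w_N\|_p\lesssim\Lambda^2N^{1/2}\cD^{1/2},
$$
and $w_0$ obeys the same bound with $N=N_0$. These bounds sum to the right-hand side of \eqref{prod}.

For $N\ge16M$, the Fourier supports give $S_{2M}(Gw_N)=S_{2M}((R_NG)w_N)$. By the Cauchy--Schwarz inequality in $N$, Minkowski's inequality and \eqref{sqG},
\begin{align*}
\Big\|\sum_{N\le N_1}|R_NG||w_N|\Big\|_2&\le\Big\|\Big(\sum_{N\le N_1}N|R_NG|^2\Big)^{1/2}\Big\|_{2q}\Big(\sum_NN^{-1}\|w_N\|_p^2\Big)^{1/2}\\
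&\lesssim\Lambda^{5/2}\cD^{1/2}.
\end{align*}
This is acceptable because $\Lambda\le M$. By \eqref{sqG} again, the terms with $N>N_1$ contribute $O(N_1^{-1})$, and $N_1^{-1}\le\eta\le\cD^{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-en}]
Let $\mathcal A$ be the multiplier with symbol $\alpha$. Since $\mathcal A\partial_x^3$ is skew-symmetric, \eqref{diff} gives
$$
\frac d{dt}\E[S_Nw\cdot\mathcal AS_Nw]=-2\,\E[S_N^2\partial_x\mathcal Aw\cdot Gw].
$$
The symbol of $\partial_x\mathcal A$ is bounded, so we may let $N\to\infty$ in the time-integrated identity. This shows that $E$ is Lipschitz. We have
$$
\partial_x\mathcal Aw=N_0^{-1}\partial_xw_0-2\Im w^+ .
$$
Since $G$ is real and symmetric, $\Im(w^+\cdot Gw^+)=2\Im w^+\cdot G\Re w^+$. Therefore
$$
\frac{dE}{dt}=-2N_0^{-1}\E[\partial_xw_0\cdot Gw]+4\,\E[w_0\cdot G\Im w^+]+4\Im\E[w^+\cdot Gw^+].
$$
In the first two terms we may apply $S_{2N_0}$ to the second factor. By \eqref{prod}, these terms are $O(\Lambda^2N_0\cD)=O(C_0q\cD)$.

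For $M\le N$, the spectrum of $w_M\otimes w_N$ lies in $[N/2,4N]$. Hence
$$
\E[w^+\cdot Gw^+]=\sum_{M\le N}c_{MN}\,\E[w_M\cdot(R_NG)w_N].
$$
By \eqref{sqG}, each term is $O(M^{-1/2}N^{-1})$. So the terms with $N>N_1$ contribute $O(\eta)$, which is $O(\cD)$.

In the remaining terms we insert \eqref{para}. To bound the error, put
$$
\tilde w_N=N|\partial_x^{-1}w_N|+|w_N|+N^{-1}|\partial_xw_N|,\qquad\Gamma^2=\sum_NN^{-1}\tilde w_N^2 .
$$
Since $w_N$ is localized at frequency $N$, we have $\|\tilde w_N\|_p\lesssim\|w_N\|_p$, and so $\|\Gamma\|_p^2\lesssim\cD$. By the Cauchy--Schwarz inequality, we have pointwise
$$
\sum_{M\le N}\tilde w_M\lesssim N^{1/2}\Gamma,\qquad\sum_{N\le N_1}\tilde w_N\omega_N\le\Gamma\Theta .
$$
Since $\frac1q+\frac2p=1$, it follows that
\begin{equation}\label{res}
\E\sum_{M\le N\le N_1}\tilde w_M\tilde w_N(\omega_N^2+\omega_M\omega_N)\lesssim\E[\Theta^2\Gamma^2]\le\|\Theta\|_{2q}^2\|\Gamma\|_p^2\lesssim q\cD .
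\end{equation}
This bounds the error and proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-nf}]
Write $a=a^\theta_M$, $f=\partial_x^{-1}w_M$, $g=\partial_x^{-1}w_N$ and $h=\partial_x^{-1}R_Nu^\theta$. Put $d_N=N^{-1/2}\|w_N\|_p$, so that $\sum d_N^2\le\cD$. By \eqref{coef},
\begin{equation}\label{afgh}
\begin{gathered}
\|a\|_{4q}\lesssim\Lambda,\qquad\|h\|_{4q}\lesssim\Lambda^{3/2}N^{-3/2},\\
\|f\|_p\lesssim M^{-1/2}d_M,\qquad\|g\|_p\lesssim N^{-1/2}d_N .
\end{gathered}
\end{equation}
Thus $|B_{MN}^\theta|\lesssim\Lambda^{5/2}M^{-1/2}N^{-2}\cD$. The sum over $M$ and $N$ is $O((\Lambda/N_0)^{5/2}\cD)$, which is the first claim.

By \eqref{diff}, the operator $\partial_t+\partial_x^3$ maps $f$, $g$ and $h$ to $\Delta_M(Gw)$, $\Delta_N(Gw)$ and $R_NF^\theta$, respectively. So $\frac d{dt}B^\theta_{MN}$ is the sum of a dispersive term, a term containing $\partial_ta$, and three forcing terms.

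\emph{The dispersive term.} Let $\partial_1,\partial_2,\partial_3$ denote $\partial_x$ acting on the three factors of $f\otimes g\otimes h$. Then
$$
\partial_1^3+\partial_2^3+\partial_3^3=3\partial_1\partial_2\partial_3+(\partial_1+\partial_2+\partial_3)Q,\qquad Q=\sum_i\partial_i^2-\sum_{i<j}\partial_i\partial_j .
$$
The sum $\partial_1+\partial_2+\partial_3$ is the total $x$-derivative. After an integration by parts, the dispersive term is therefore
$$
-3I_{MN}^\theta+\E\,(\partial_xa)\big[Q(f\otimes g\otimes h)\big].
$$
Since $\nabla^4V$ is bounded, $|\partial_xa|\lesssim M\omega_M$. Since $M\le N$,
$$
|Q(f\otimes g\otimes h)|\lesssim N^2\cdot\frac{\tilde w_M}M\cdot\frac{\tilde w_N}N\cdot\frac{\omega_N}N .
$$
The product of these bounds is $\tilde w_M\tilde w_N\omega_M\omega_N$. By \eqref{res}, the errors sum to $O(q\cD)$.

\emph{The term containing $\partial_ta$.} Assumption \ref{as1} and \eqref{A12} give
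\begin{equation}\label{dF}
\|\delta_yF^\theta\|_{4q}\lesssim\Lambda^2\sqrt{q|y|}=\Lambda^{7/2}|y|^{1/2}.
\end{equation}
Since $\Lambda\le M$, we deduce that
$$
\|\partial_ta\|_{4q}\lesssim\|\partial_x^3S_Mu^\theta\|_{4q}+\|\partial_xS_MF^\theta\|_{4q}\lesssim\Lambda^{3/2}M^{5/2}+\Lambda^{7/2}M^{1/2}\lesssim\Lambda^{3/2}M^{5/2}.
$$
By \eqref{afgh}, $|\E\,(\partial_ta)[f,g,h]|\lesssim q\,(M/N)^2d_Md_N$. By Schur's test, the sum over $M\le N$ is $O(q\cD)$.

\emph{The forcing terms.} Since $\Delta_M=\Delta_MS_{2M}$, estimate \eqref{prod} gives $\|\Delta_M(Gw)\|_2\lesssim\Lambda^2M^{1/2}\cD^{1/2}$, and similarly for $N$. By \eqref{dF}, $\|R_NF^\theta\|_{4q}\lesssim\Lambda^{7/2}N^{-1/2}$. We use \eqref{afgh} and H\"older's inequality, noting that $\frac1{4q}+\frac12+\frac1p+\frac1{4q}=1$. This gives
\begin{align*}
|\E\,a[\Delta_M(Gw),g,h]|&\lesssim\Lambda^{9/2}M^{1/2}N^{-2}\cD,\\
|\E\,a[f,\Delta_N(Gw),h]|+|\E\,a[f,g,R_NF^\theta]|&\lesssim\Lambda^{9/2}M^{-1/2}N^{-1}\cD .
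\end{align*}
The sums over $M\le N$ are $O(\Lambda^{9/2}N_0^{-3/2}\cD)$, which is $O(q\cD)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-stab}]
Let
$$
B=\frac43\Im\sum_{M\le N\le N_1}c_{MN}\int_0^1B^\theta_{MN}\,d\theta .
$$
By Lemmas \ref{lem-prod} and \ref{lem-nf}, we can fix $C_0$, independently of $q$, so that $|B|\le\frac12(E+\eta)$. Then $\tilde E=E+B+\eta$ is comparable to $E+\eta$. The terms $I^\theta_{MN}$ cancel in its derivative, so Lemmas \ref{lem-prod}--\ref{lem-nf} give
$$
\Big|\frac{d\tilde E}{dt}\Big|\le C_1q\,\tilde E ,
$$
with $C_1$ independent of $q$. By Gronwall's lemma, for every integer $q\ge C_0$,
$$
d(t)\le Cq^{1/3}e^{C_1q|t-s|}\big(d(s)+2^{-q}\big).
$$
Take $\tau=(\log2)/(4C_1)$, so that the exponential is at most $2^{q/4}$. If $d(s)=0$, let $q\to\infty$. If $d(s)$ is small and positive, choose $q$ with $2^{-q-1}<d(s)\le2^{-q}$. This gives $d(t)\le Cd(s)^{1/2}$. In the remaining case the bound is trivial, because $d\lesssim1$.
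\end{proof}

\section{Mixing}

In this section Assumption \ref{as2} holds, so that $\|\nabla^2W\|\le\kappa m$. Put
$$
\lambda=\sqrt{m/8},\qquad\zeta(x)=\lambda\operatorname{dist}(x,L\Z).
$$
Choose $\kappa'\in(\kappa,\sqrt3/2)$ so that $\gamma=(\frac{\sqrt3}2-\kappa')m\lambda$. Let $p_\varepsilon$ be the kernel of $P_\varepsilon$ on $\R$. We take $\varepsilon>0$ so small that
\begin{equation}\label{eps}
\kappa\Big(\int_\R p_\varepsilon(y)e^{\lambda|y|}\,dy\Big)^2<\kappa'.
\end{equation}
Gradients are taken in the range of $\Pi_K$, for the scalar product of $L^2(\T_L)$.

\subsection{Estimates on the Galerkin processes}

We use two classical facts about a probability measure $\nu\propto e^{-U}$ on a Euclidean space, where $\nabla^2U\ge Q\ge cI$ for a fixed matrix $Q$ and some $c>0$.
\begin{itemize}
\item The centered absolute moments of order $k\ge1$ of a linear form under $\nu$ are at most those under the Gaussian measure with covariance $Q^{-1}$ \cite[Theorem 5.1]{BL}.
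\item If $\nu'\propto e^{-U'}$, the quadratic Wasserstein distance between $\nu$ and $\nu'$ is at most $c^{-1}\|\nabla U-\nabla U'\|_{L^2(\nu')}$. This combines the Talagrand and logarithmic Sobolev inequalities \cite{OV}.
\end{itemize}

\begin{lemma}\label{lem-conv}
There is a function $K_0(L)$ such that the laws of the Galerkin processes converge to $\PP_\infty$ along any sequence with $\varepsilon\to0$, $L\to\infty$ and $K\ge K_0(L)$.
\end{lemma}

\begin{proof}
The Hessian of $H_{\varepsilon,L,K}$ is at least $(1-\kappa)m-\partial_x^2$. By the first fact, a field $u$ with law $\nu_{\varepsilon,L,K}$ satisfies
$$
\|u-\E u\|_k\le C_k,\qquad\|\delta_yu\|_k\le C_k|y|^{1/2},
$$
uniformly in $\varepsilon\ge0$, $L\ge3$ and $K$. The zero mode of the identity $\E\nabla H_{\varepsilon,L,K}=0$ reads $m\E u=-\E\nabla W(Pu)$. Hence $m|\E u|\le\kappa m|\E u|+C$, and \eqref{rough} holds.

Since $\nabla W$ is Lipschitz, the bound on increments gives
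$$
\|P\nabla W(Pu)-\Pi_K\nabla W(u)\|_2\lesssim\varepsilon^{1/4}.
$$
By the second fact, $\nu_{\varepsilon,L,K}$ and $\nu_{0,L,K}$ have a coupling $(u,u')$ with $\E\int_{\T_L}|u-u'|^2\lesssim L\varepsilon^{1/2}$. After averaging this coupling over translations, $\|u-u'\|_2\lesssim\varepsilon^{1/4}$.

By \eqref{galconv}, we can choose $K_0(L)\ge L$ so that $\nu_{0,L,K}$ is within Prokhorov distance $1/L$ of $\rho_L$ for $K\ge K_0(L)$. The finite-dimensional marginals of $\nu_{\varepsilon,L,K}$ then converge to those of $\rho$. By Lemma \ref{lem-comp}, the processes are tight, and every limit point is a homogeneous solution with law $\rho$ at each time. Theorem \ref{th1}(iii) identifies its law as $\PP_\infty$.
\end{proof}

\begin{lemma}\label{lem-cov}
Let $K$ be large enough, depending on $\varepsilon$ and $L$. Then, for all $\cC^1$ functions $f,g$ with bounded gradients on the range of $\Pi_K$,
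$$
|\Cov_{\nu_{\varepsilon,L,K}}(f,g)|\le\frac1{(\frac78-\kappa')m}\,\sup\|e^{-\zeta}\nabla f\|_{L^2(\T_L)}\,\sup\|e^{\zeta}\nabla g\|_{L^2(\T_L)}.
$$
\end{lemma}

\begin{proof}
Note that $\kappa'<\sqrt3/2<7/8$. Let $U_s$ be the stationary Langevin diffusion with generator $\Delta-\nabla H_{\varepsilon,L,K}\cdot\nabla$, and let $\mathcal T_s$ be its semigroup. Then
$$
\Cov(f,g)=\int_0^\infty\E\an{\nabla\mathcal T_sf(U_0),\nabla g(U_0)}\,ds=\int_0^\infty\E\an{\nabla f(U_s),j_s}\,ds .
$$
Here $j_s$ solves the linearized equation
$$
\partial_sj=-\big(m-\partial_x^2+P\,\nabla^2W(PU_s)\,P\big)j,\qquad j_0=\nabla g(U_0).
$$
On $L^2(\T_L)$, we have
$$
\|e^\zeta Pe^{-\zeta}\|\le\int p_\varepsilon(y)e^{\lambda|y|}\,dy+e^{\lambda L-\varepsilon K^2}.
$$
So, by \eqref{eps}, $\|e^\zeta P\,\nabla^2W\,Pe^{-\zeta}\|\le\kappa'm$ for large $K$. Moreover,
$$
\an{e^{2\zeta}j,-\partial_x^2j}=\|\partial_x(e^\zeta j)\|_{L^2}^2-\|\zeta'e^\zeta j\|_{L^2}^2\ge-\frac m8\|e^\zeta j\|_{L^2}^2 .
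$$
Hence $\|e^\zeta j_s\|_{L^2}\le e^{-(\frac78-\kappa')ms}\|e^\zeta j_0\|_{L^2}$. The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem-grad}
Let $\varphi\in\cC_c^\infty(\R;\R^n)$ and $t\ge0$. Let $u$ solve \eqref{gal} with datum $u_0$. Then
$$
\limsup_{L\to\infty}\ \limsup_{K\to\infty}\ \sup_{u_0}\Big\|e^{-\zeta}\,\nabla_{u_0}\!\int_\R u(t)\cdot\varphi\Big\|_{L^2(\T_L)}\le C_\varphi e^{-\gamma t},
$$
where $C_\varphi$ does not depend on $\varepsilon$ or $t$.
\end{lemma}

\begin{proof}
Let $\varphi^{\rm per}=\sum_{i\in\Z}\varphi(\cdot+iL)$. Put $G_s=\nabla^2W(Pu(t-s))$, so that $\|G_s\|_{L^\infty}\le\kappa m$. The gradient in the statement is the value at $s=t$ of the solution of the adjoint equation
$$
\partial_s\psi=-(m-\partial_x^2+PG_sP)\partial_x\psi,\qquad\psi(0)=\Pi_K\varphi^{\rm per}.
$$
As $K\to\infty$, we have $P\to P_\varepsilon$ and $P\partial_x\to P_\varepsilon\partial_x$ in operator norm on $L^2(\T_L)$. By Duhamel's formula, we may replace $P$ by $P_\varepsilon$ and the datum by $\varphi^{\rm per}$. The error tends to zero in $L^2(\T_L)$, uniformly in $G$. The new solution is the periodization $\psi^{\rm per}$ of the solution on the line of
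\begin{equation}\label{adj}
\partial_s\psi=-(m-\partial_x^2+P_\varepsilon G_sP_\varepsilon)\partial_x\psi,\qquad\psi(0)=\varphi .
\end{equation}

The free evolution in \eqref{adj} is a group on $H^2\cap\an x^{-1}L^2$. For $s\ge0$, it is also a semigroup on each space $e^{\lambda x}H^k$, by \eqref{symb} below. The operator $P_\varepsilon G_sP_\varepsilon\partial_x$ is bounded on all these spaces. So the Duhamel series converges in all of them. In particular, $\|x\psi(t)\|_{L^2}\le C(\varepsilon,t,\varphi)$, uniformly in $G$.

The function $\tilde\psi=e^{-\lambda x}\psi$ solves \eqref{adj} with $\partial_x$ replaced by $\partial_x+\lambda$, including inside $P_\varepsilon$. Let $D_\lambda$ be the multiplier with symbol $\varrho=(\lambda^2+\xi^2)^{1/2}=|i\xi+\lambda|$. Since $\lambda^2=m/8$,
\begin{equation}\label{symb}
\Re\big[(m-(i\xi+\lambda)^2)(i\xi+\lambda)\big]=\lambda\Big(3\varrho^2+\frac m2\Big)\ge2\lambda\varrho\sqrt{\frac{3m}2}=\frac{\sqrt3}2\,m\varrho .
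\end{equation}
The operator $e^{\varepsilon(\partial_x+\lambda)^2}$ has norm $e^{\varepsilon\lambda^2}$, and $\kappa e^{2\varepsilon\lambda^2}\le\kappa'$ by \eqref{eps}. Pairing the equation with $D_\lambda\tilde\psi$, we get
$$
\frac12\frac d{ds}\|D_\lambda^{1/2}\tilde\psi\|_{L^2}^2\le-\Big(\frac{\sqrt3}2-\kappa'\Big)m\|D_\lambda\tilde\psi\|_{L^2}^2\le-\gamma\|D_\lambda^{1/2}\tilde\psi\|_{L^2}^2 .
$$
Therefore $\|e^{-\lambda x}\psi(t)\|_{L^2(\R)}\le C_\varphi e^{-\gamma t}$. Finally, with $I_L=[-L/2,L/2]$,
\begin{align*}
\|e^{-\zeta}\psi^{\rm per}(t)\|_{L^2(\T_L)}&\le\|e^{-\lambda|x|}\psi(t)\|_{L^2(I_L)}+\sum_{i\ne0}\|\psi(t)\|_{L^2(I_L+iL)}\\
&\le C_\varphi e^{-\gamma t}+CL^{-1}\|x\psi(t)\|_{L^2}.
\end{align*}
The last term tends to zero as $L\to\infty$.
\end{proof}

\subsection{Decay of correlations and the Kolmogorov property}

\begin{proof}[Proof of Theorem \ref{th2}]
Fix $f$, $g$ and the times $t_j$. For a Galerkin process, view the two random variables in \eqref{mix} as functions of $u_0$, and apply Lemma \ref{lem-cov}. The weighted gradient of the first is bounded by the chain rule and Lemma \ref{lem-grad}. The gradient of the second is a combination of the functions $\Pi_K\varphi_i^{\rm per}$. For large $L$,
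$$
\|e^\zeta\Pi_K\varphi_i^{\rm per}\|_{L^2(\T_L)}\to\|e^{\lambda|x|}\varphi_i\|_{L^2(\R)}\qquad\text{as }K\to\infty .
$$
Take a sequence $\varepsilon\to0$. For each $\varepsilon$, choose $L$ large and then $K$ large. The Galerkin processes then satisfy \eqref{mix} up to an error that tends to zero. By Lemma \ref{lem-conv}, we may pass to the limit, and \eqref{mix} follows.

For the last statement we use the Rokhlin--Sinai criterion \cite{RS}. It states that an automorphism of a Lebesgue space is Kolmogorov if there is an increasing sequence of finite partitions that generates the $\sigma$-algebra, and such that the itinerary process of each partition has a trivial tail. The inverse of a Kolmogorov automorphism is Kolmogorov, so we may assume $t>0$. Put $\eta_j=e^{-\gamma jt/2}$.

Choose test functions $(\varphi_i)_{i\ge1}$ such that the variables $X_i=\int\phi\cdot\varphi_i$ generate the Borel $\sigma$-algebra. For almost every $b\in\R$ and every $i$,
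\begin{equation}\label{cut}
\sum_{j\ge1}\rho\big(|X_i-b|\le\eta_j\big)<\infty ,
\end{equation}
because the integral of this sum over $b$ equals $2\sum_j\eta_j$. Fix a countable dense set of such $b$. The corresponding sets $\{X_i\le b\}$ generate the $\sigma$-algebra. Let $\mathcal P$ be the partition generated by finitely many of them.

Let $g$ be a $\cC^1_b$ function of finitely many $X_i$. Take $d$ large enough that $\mathcal P$ and $g$ involve only $X_1,\dots,X_d$. A function of the $\mathcal P$-itinerary at the times $j_0t,\dots,j_1t$ has the form $f(X(j_0t),\dots,X(j_1t))$, where $f$ is a step function. Assume $|f|\le1$. In the variable corresponding to time $jt$, convolve $f$ with a smooth probability density supported in $[-\eta_j,\eta_j]^d$. The result $\tilde f$ satisfies $\|\nabla_j\tilde f\|_{L^\infty}\lesssim\eta_j^{-1}$. It agrees with $f$ unless some coordinate of some $X(jt)$ is within $\eta_j$ of one of the cut points of $\mathcal P$. By \eqref{mix} and the invariance of $\rho$,
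$$
|\Cov_\rho(f,g)|\le C_{g,\mathcal P}\sum_{j\ge j_0}\Big(\eta_j+\sum_{(i,b)}\rho\big(|X_i-b|\le\eta_j\big)\Big),
$$
where the inner sum runs over the finitely many sets defining $\mathcal P$.

By \eqref{cut}, the right-hand side tends to zero as $j_0\to\infty$, uniformly in $j_1$ and $f$. So every bounded tail-measurable function is uncorrelated with every such $g$. These $g$ are dense in $L^2(\rho)$, and hence the tail is trivial.
\end{proof}

\end{document}
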